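\documentclass{amsart}
\usepackage{fullpage}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\Dl}{\Delta}
\newcommand{\Lm}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\lm}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\sm}{\setminus}
\newcommand{\sse}{\subseteq}
\newcommand{\st}{\;|\;}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\begin{document}
\title{Edge elements of arbitrary variable degree}
\author{Claude}
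\date{Autonomous unpublished manuscript}

\begin{abstract}
 We study finite element differential forms on a shape-regular simplicial
 mesh, with an arbitrary polynomial degree on each element. In dimensions
 two and three we prove a uniform discrete Poincar\'e inequality and
 discrete compactness, so $hp$ edge elements produce no spurious Maxwell
 eigenvalues. In dimension $n$ the same holds for $k$-forms if and only if
 $k$ is $0$, $n-2$ or $n-1$. The main tool is a compact extension operator
 built from Whitney forms and fibre integration.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

In this paper we determine when the finite element de Rham complex stays
stable if each element of the mesh carries its own polynomial degree, with
no relation assumed between the degrees of neighbouring elements.

The question comes from the computation of Maxwell eigenvalues. The curl
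operator has an infinite-dimensional kernel, and a plausible discretisation
can turn part of that kernel into positive eigenvalues that approximate
nothing. The property that excludes this is Kikuchi's discrete
compactness~\cite{ki:dcp}. It is known for N\'ed\'elec's edge elements when
the degree is bounded and the mesh size $h$ tends to
zero~\cite{ki:dcp,mode:dca}. Finite element exterior calculus extends this
to all dimensions, by means of projections that commute with $d$ and are
bounded in $L^2$ \cite{afw:feec,chwi:spf}. However, the methods that
converge fastest on polyhedra change both the mesh size and the degree $p$
from one element to the next, using the spaces of~\cite{dmvr:drd}. The
stability theory of these $hp$ spaces has remained incomplete.

Boffi, Costabel, Dauge and Demkowicz~\cite{bcdd:hp} proved discrete
compactness for $hp$ elements on rectangles. Together with
Hiptmair~\cite{bcddh:dcp} they then treated the $p$-version in dimensions
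two and three, with a common degree on a fixed mesh, and left the case of
variable degree open. Their method finds a potential on each element using
the regularised Poincar\'e operator of Costabel and
McIntosh~\cite{como:bog}. The restriction of that potential to a face has
the degree of the element, which is too high if a neighbour has lower
degree. Later work gives Poincar\'e constants in three dimensions that are
independent of $h$ and of a common degree $p$; see the
review~\cite{egpv:dpi}. Recent results on scalar tetrahedral spaces of
variable degree~\cite{lizh:stp} assume a bound on the variation of the
degree. For tetrahedral edge elements with unrestricted degrees, we know of
no earlier proof of either a uniform Poincar\'e inequality or discrete
compactness.

We will prove both, and show that they depend on the dimension in an
essential way. For $k$-forms in $\R^n$ they hold when
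$k\in\{0,n-2,n-1\}$, which covers the whole complex if $n\leq 3$. For
$1\leq k\leq n-3$ they are false, and there are spurious eigenvalues tending
to zero. We also show that for every $n\geq 2$ there are no commuting
projections bounded in $L^2$ uniformly over all choices of degrees. Thus the
usual route to spectral convergence is closed even in the cases where the
conclusion is true.

Our main tool has a parallel in rational homotopy theory.
Strickland~\cite{st:css} replaced the dual of Sullivan's complex of
polynomial forms by a much smaller complex of \emph{de Rham chains}, which
are polynomial multivector fields on the faces of a simplicial complex.
Their boundaries are given by an explicit formula, and they remain
polynomial under integration along fibres, acquiring explicit powers of the
barycentric coordinates. We use similar powers to cancel the denominators in a
rational extension formula. This gives an extension operator for closed
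forms, in any dimension, that preserves degree and is compact in $L^2$. The
negative results come from looking at cycles: the elements of low
degree can meet along thin faces, and can then carry a cycle which
polynomial forms detect but Sobolev forms do not.

Several ingredients have earlier sources. The averaging maps and Whitney
weights of Section~\ref{sec-chains} are close relatives of those used by
Falk and Winther in their bubble transform~\cite{fawi:btd} and their
blended extensions~\cite{fawi:cpp}. Bounded polynomial extensions on a
tetrahedron are due to Demkowicz, Gopalakrishnan and
Sch\"oberl~\cite{dgs:peo}. The local splitting of a form into a polynomial
and the derivative of an $H^2$ form is taken from~\cite{bcddh:dcp}. What
lets us vary the degree is that each face takes its potential from an
adjacent element of least degree. These potentials cannot be bounded
separately on faces of codimension two, but their differences can.

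Appendix~\ref{apx-forms} fixes our notation for polynomial forms and states
the results that we quote. Appendix~\ref{apx-approx} proves an approximation
lemma needed for the counterexamples.

\section{Forms of variable degree}\label{sec-forms}

Let $D\subset\R^n$ be a bounded Lipschitz polyhedral domain, with
$n\geq 2$. A \emph{mesh} is a finite triangulation $K$ of $\overline{D}$ by
straight simplices. We identify a simplex $F$ with its set of vertices, and
write $\Dl_F$ for the geometric simplex when the distinction matters. The
$n$-simplices are called \emph{elements}. For an element $T$ we write $h_T$
for the diameter and $N_T$ for the union of the elements that meet $T$. We
say that $K$ is \emph{$\sigma$-regular} if each $h_T$ is at most $\sigma$
times the inradius of $T$.

We treat natural and essential boundary conditions together. Let $L$ be
either the empty complex or the subcomplex that triangulates $\partial D$.
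In the first case, $\CH^k$ is the space of forms $u\in L^2\Lm^k(D)$ with
$du\in L^2$. In the second case we require the extension of $u$ by zero to
have this property on $\R^n$. We give $\CH^k$ the graph norm, and let
$Z\leq\CH^k$ be the subspace of closed forms. An unadorned norm is the $L^2$
norm on $D$.

We write $\Om^k(K,L)\leq\CH^k$ for the space of families of polynomial
$k$-forms $u_F$ on the simplices of $K$ that are compatible under
restriction and vanish on $L$. Restriction of forms always means pullback.

\begin{definition}\label{defn-hp}
 A \emph{degree function} $p$ assigns an integer $p_T\geq 1$ to each element
 $T$. We put
 \begin{align*}
  V^{k,-}_p &= \{u\in\Om^k(K,L)\st u_T\in P^-_{p_T}\text{ for all elements }T\} \\
  V^k_p &= \{u\in\Om^k(K,L)\st u_T\in P_{p_T}\text{ for all elements }T\}.
 \end{align*}
 An \emph{$hp$ space} is a vector space $V$ with
 $V^{k,-}_p\leq V\leq V^k_p$ for some $K$ and $p$. For any simplex $F$ we
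 put $p_F=\min\{p_T\st T\supseteq F\}$, so $p_G\leq p_F$ whenever
 $G\sse F$.
\end{definition}

\begin{remark}
 A form in $V^{k,-}_p$ automatically restricts to an element of
 $P^-_{p_F}$ on $F$; this is the usual minimum rule. For $n=3$ and $k=1$,
 the spaces $V^{k,-}_p$ and $V^k_p$ are the edge elements of the first and
 second kinds.
\end{remark}

We can now state our three theorems. They will be proved in
Sections~\ref{sec-potentials}, \ref{sec-spectrum} and~\ref{sec-cycles}
respectively.

\begin{theorem}\label{thm-potential}
 Suppose that $k\in\{0,n-2,n-1\}$. There is a compact set
 $\CK\subset L^2\Lm^k(D)$, depending only on $D$, $k$ and $\sigma$, with the
 following property. For every $\sigma$-regular mesh, every degree function
 $p$ and every $w\in V^k_p$, there exists $v\in V^{k,-}_p$ with $dv=dw$ and
 $v\in\|dw\|\,\CK$.
\end{theorem}

For the next statement, give $L^2\Lm^k(D)$ and $L^2\Lm^{k+1}(D)$ any inner
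products equivalent to the standard ones. This allows bounded, measurable,
uniformly positive material coefficients. For a subspace $V\leq\CH^k$, an
\emph{eigenvalue of $V$} is a number $\mu$ for which some nonzero $w\in V$
satisfies $\ip{dw,du}=\mu\ip{w,u}$ for all $u\in V$. We call a sequence of
subspaces $V_j$ \emph{approximating} if $\dist(u,V_j)\to 0$ in the graph
norm for every $u\in\CH^k$.

\begin{theorem}\label{thm-spectrum}
 Suppose that $k\in\{0,n-2,n-1\}$. Let $(V_j)$ be any sequence of $hp$
 spaces on $\sigma$-regular meshes, and let $X_j$ be the orthogonal
 complement of $Z\cap V_j$ in $V_j$.
 \begin{itemize}
  \item[(a)] We have $\|w\|\leq C\|dw\|$ for all $w\in X_j$, where $C$
   depends only on $D$, $k$, $\sigma$ and the inner products.
  \item[(b)] If $(V_j)$ is approximating, then every sequence $w_j\in X_j$
   with $\|dw_j\|$ bounded has a subsequence that converges in $L^2$ to an
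   element of $Z^\perp$.
  \item[(c)] If $(V_j)$ is approximating then, for each $i$, the $i$th
   positive eigenvalue of $V_j$ converges to the $i$th positive eigenvalue
   of $\CH^k$, counting with multiplicity.
 \end{itemize}
\end{theorem}

\begin{theorem}\label{thm-failure}
 Suppose that $1\leq k\leq n-1$. There is a mesh of $D$ and a union $R$ of
 its elements with the following properties. For $q\leq r$, let $V_{q,r}$ be
 an $hp$ space whose degree is $q$ on the elements of $R$ and $r$ on the
 others. Fix $q$ and let $r$ tend to infinity.
 \begin{itemize}
  \item[(a)] If $\pi_r$ is a projection of $L^2\Lm^k(D)$ onto $V_{q,r}$ with
   $\pi_r(Z)\sse Z$, then the $L^2$ operator norm of $\pi_r$ tends to
   infinity.
  \item[(b)] If $k\leq n-3$, then the least positive eigenvalue of $V_{q,r}$
   tends to zero.
 \end{itemize}
 In particular, for $1\leq k\leq n-3$ there is an approximating sequence on
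 this one mesh for which all three conclusions of
 Theorem~\ref{thm-spectrum} fail.
\end{theorem}

\begin{remark}
 Any projection that commutes with $d$ preserves closed forms, so
 Theorem~\ref{thm-failure}(a) applies to all such projections. In the
 positive results the case $k=0$ is elementary, and the main content lies in
 the case $k=n-2$. We do not treat hanging nodes or anisotropic elements,
 and we do not give a rate of convergence.
\end{remark}

\section{De Rham chains and extension}\label{sec-chains}

In this section $F$ and $G$ are abstract finite ordered sets, and $L^2$ norms
are taken on the standard simplices. We assume that $k\geq 1$.

\begin{definition}
 A form $u\in\Om^k_G$ is a \emph{closed bubble} if $du=0$, and $u$ restricts
 to zero on every proper face of $\Dl_G$, and also $\int_{\Dl_G}u=0$ if
 $k=\dim G$.
\end{definition}

\begin{proposition}\label{prop-extension}
 For $G\subsetneq F$ with $\dim G\geq k$ there are compact operators
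 \[ E_G^F\colon L^2\Lm^k(\Dl_G)\to L^2\Lm^k(\Dl_F) \]
 with the following property, in which $E_G^G$ means the identity. If $u$ is
 a closed bubble in $P_r$, then $E^F_Gu$ is a closed form in $P_r$. Its
 restriction to a face $F'\sse F$ is $E_G^{F'}u$ if $G\sse F'$, and is zero
 otherwise.
\end{proposition}

We prepare for the proof by recalling the chains of~\cite{st:css}. Put
$m=\dim G$, and write $y_i$ for the barycentric coordinates on $\Dl_G$. Let
$\Theta_{G,q}$ be the space of polynomial $q$-vector fields on $\Dl_G$, and
put $\Phi_{G,q}=\bigoplus_{\emptyset\neq J\sse G}\Theta_{J,q}$. An element of
$\Theta_{J,q}$ acts on $q$-forms by contraction followed by integration over
$\Dl_J$. This makes $\Phi_{G,*}$ a subcomplex of the dual of $\Om^*_G$
\cite[Sections 2 and 3]{st:css}. The boundary of a chain in $\Theta_{G,q}$
has the form $\delta'+\delta''$, where $\delta'$ is a divergence and
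$\delta''$ is a sum of chains on the facets.

As $G$ is ordered, we can write each chain in $\Theta_{G,q}$ uniquely as
$u\mapsto\int_{\Dl_G}\zeta\wedge u$ with $\zeta\in\Om_G^{m-q}$, and we will
use $\zeta$ as the name of the chain. Up to sign, $\delta'$ is then $d\zeta$,
and the components of $\delta''$ are the restrictions of $\zeta$ to the
facets.

\begin{definition}\label{defn-J}
 Put $G^+=\{*\}\amalg G$, so $\Dl_{G^+}$ is the cone on $\Dl_G$. We write
 $\lm_i$ for its barycentric coordinates. For $S\sse G$ we put
 \[ \tau_S=\lm_*+\sum_{i\in S}\lm_i=1-\sum_{i\in G\sm S}\lm_i, \]
 and we define $\Psi_S\colon\Dl_G\times\Dl_{G^+}\to\Dl_G$ by
 \[ \Psi_S(y,\lm)_i=
     \begin{cases}
      \tau_Sy_i & \text{ if } i\in S \\
      \lm_i+\tau_Sy_i & \text{ if } i\not\in S.
     \end{cases}
 \]
 For a chain $\zeta\in\Om_G^{m-q}$ and a form $u\in\Om^k_G$ we put
 \[ J_S(\zeta)u=\int_{\Dl_G}\zeta\wedge\Psi_S^*u\in\Om^{k-q}_{G^+}. \]
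 Here we integrate along the first factor, with the convention that
 $\int\alpha(y)\wedge\beta(\lm)=(\int\alpha)\beta$.
\end{definition}

\begin{lemma}\label{lem-divisible}
 We have $J_S(\zeta)u=\tau_S^q\,I_S(\zeta)u$, where
 \[ (I_S(\zeta)u)(\lm)=\int_{\Dl_G}a(y)\,u(\Psi_S(y,\lm))\,dy \]
 for some matrix $a$ of polynomials that does not depend on $u$. The
 operator $I_S(\zeta)$ sends $P_r$ into $P_r$, and is compact as an operator
 from $L^2(\Dl_G)$ to $L^2(\Dl_{G^+})$.
\end{lemma}
\begin{proof}
 Write $\epsilon_i$ for the vertices of $\Dl_G$. The derivative of $\Psi_S$
 is
 \[ \tau_S\,dy+\sum_{i\in G\sm S}(\epsilon_i-y)\,d\lm_i. \]
 Only the part of $\Psi_S^*u$ of degree $q$ in $dy$ contributes to the
 integral, and this gives the stated formula. As $\Psi_S$ is affine in $\lm$,
 the operator $I_S(\zeta)$ preserves $P_r$.

 Now substitute $x=\Psi_S(y,\lm)$. This exhibits $I_S(\zeta)$ as an integral
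 operator whose kernel is bounded by $C\tau_S^{-m}$, and whose integral in
 absolute value over $x$ is bounded by $C$. Use the $\lm_i$ with $i\in G$ as
 coordinates in $\R^{m+1}$. On the support of the kernel we have
 $|x-\lm|:=\max_{i\in G}|x_i-\lm_i|\leq\tau_S$. For fixed $x$, the integral
 of the absolute value of the kernel over the region $\tau_S<\varepsilon$ is
 therefore at most
 \[ C\int_{|x-\lm|<\varepsilon}|x-\lm|^{-m}\,d\lm\leq C'\varepsilon. \]
 By Schur's test, this region contributes an operator of norm
 $O(\varepsilon^{1/2})$. On the remaining region the kernel is bounded, so it
 gives a Hilbert--Schmidt operator. Thus $I_S(\zeta)$ is a norm limit of
 compact operators.
\end{proof}

The average $J_\emptyset(\phi_G)u$ extends $u$ to the cone, but it does not
vanish on the sides. We will correct it using de Rham cycles whose
coefficients are Whitney forms.

\begin{construction}\label{cons-cycle}
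 Fix $S\sse G$. Consider the exterior algebra on generators $e_i$ for
 $i\in G$ and $f_i$ for $i\in S$, and put $f_i=0$ for $i\not\in S$. Define a
 linear map $W$ from this algebra to the forms on $\Dl_G\times\Dl_{S^+}$ by
 \[ W(e_If_A)=\phi_I\wedge\phi_{*A}\quad\text{ if }I\neq\emptyset,
     \qquad W(f_A)=0.
 \]
 Here $\phi_I$ lives on the first factor and $\phi_{*A}$ on the second. We
 put
 \[ \om_S=W\Bigl(\bigwedge_{i\in G}(e_i+f_i)\Bigr)
     =\sum_{A\sse S,\;A\neq G}\pm\,\phi_{G\sm A}\wedge\phi_{*A}.
 \]
 If $S\neq\emptyset$ we also choose $l\in S$ and put
 \[ \eta_S=W\Bigl(\bigwedge_{i\in G\sm\{l\}}(e_i+f_i)\Bigr). \]
\end{construction}

\begin{lemma}\label{lem-cycle}
 \begin{itemize}
  \item[(a)] If $S\neq G$ then $d\om_S=0$, whereas $d\om_G=\pm\phi_{*G}$.
  \item[(b)] If $\emptyset\neq S\neq G$ then $d\eta_S=\pm\om_S$.
  \item[(c)] The forms $\om_S$ and $\eta_S$ restrict to zero on $y_i=0$ for
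   all $i\in G\sm S$.
  \item[(d)] For $i\in S$, the restriction of $\om_S$ to
   $\Dl_G\times\Dl_{(S\sm\{i\})^+}$ is $\om_{S\sm\{i\}}$. If
   $S\neq\emptyset$, the restriction to $\Dl_G\times\Dl_S$ is zero.
 \end{itemize}
\end{lemma}
\begin{proof}
 Put $\theta=\sum_i(e_i+f_i)$. By~\eqref{eq-whitney} we have
 $d\phi_I=\sum_i\phi_{iI}$ and $d\phi_{*A}=-\sum_{i\in S}\phi_{*iA}$. As
 $\phi_I$ has degree $|I|-1$, it follows that
 $dW(e_If_A)=W(\theta e_If_A)$ whenever $I\neq\emptyset$. We also have
 \[ \theta\bigwedge_{i\in G}(e_i+f_i)=0,\qquad
    \theta\bigwedge_{i\neq l}(e_i+f_i)=\pm\bigwedge_{i\in G}(e_i+f_i).
 \]
 If $i\in G\sm S$ then every monomial in these two products contains $e_i$.
 This proves~(b) and~(c), and the first claim in~(a). If $S=G$ then the first
 product has just one monomial $f_G$ with $I=\emptyset$, so
 $d\om_G=-W(\theta f_G)=-(\sum_iy_i)\phi_{*G}=-\phi_{*G}$. Finally, (d) holds
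 because a Whitney form restricts to zero on any face that omits one of its
 vertices.
\end{proof}

\begin{definition}\label{defn-Y}
 Where $\tau_S>0$, let $\varrho_S\colon\Dl_{G^+}\to\Dl_{S^+}$ be the
 projection with coordinates $\lm_i/\tau_S$. We put
 \[ Y_Su=\int_{\Dl_G}(1\times\varrho_S)^*\om_S\wedge\Psi_S^*u,
    \qquad
    Eu=\sum_{S\sse G}(-1)^{|S|}Y_Su.
 \]
\end{definition}

\begin{lemma}\label{lem-Y}
 The operator $Y_S$ is compact from $L^2(\Dl_G)$ to $L^2(\Dl_{G^+})$. If $u$
 is a closed bubble in $P_r$, then $Y_Su$ is a closed form in $P_r$.
\end{lemma}
\begin{proof}
 We have $\varrho_S^*\phi_{*A}=\tau_S^{-|A|-1}\phi_{*A}$, where the form on
 the right is the Whitney form on $\Dl_{G^+}$. The chain $\phi_{G\sm A}$ has
 dimension $|A|$, so Lemma~\ref{lem-divisible} gives
 \[ Y_Su=\sum_{A\sse S,\;A\neq G}
      \pm\,\tau_S^{-1}\phi_{*A}\wedge I_S(\phi_{G\sm A})u.
 \]
 The coefficients of $\tau_S^{-1}\phi_{*A}$ are bounded, because
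 $\lm_i\leq\tau_S$ for $i\in S^+$. Thus $Y_S$ is compact.

 Now let $u$ be a closed bubble in $P_r$. If $i\in S$ then $\Psi_S$ sends the
 facet $y_i=0$ into the boundary of $\Dl_G$, so $\Psi_S^*u$ restricts to zero
 there. If $i\not\in S$ then Lemma~\ref{lem-cycle}(c) applies instead. Thus
 no $\delta''$ terms arise when we integrate $\Psi_S^*u$ against $\om_S$ or
 $\eta_S$, and these integrals commute with $d$ up to sign. There are three
 cases.
 \begin{itemize}
  \item[(a)] If $S=\emptyset$ then $Y_Su=I_\emptyset(\phi_G)u$, which lies in
   $P_r$. It is closed by Lemma~\ref{lem-cycle}(a).
  \item[(b)] If $\emptyset\neq S\neq G$ then Lemma~\ref{lem-cycle}(b) gives
   $Y_Su=\pm d\beta$, where
   \[ \beta=\int_{\Dl_G}(1\times\varrho_S)^*\eta_S\wedge\Psi_S^*u
       =\sum_{A\sse S\sm\{l\}}\pm\,\phi_{*A}\wedge
         I_S(\phi_{G\sm(A\cup\{l\})})u.
   \]
   Indeed, the chains here have dimension $|A|+1$, so the power of $\tau_S$
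   in Lemma~\ref{lem-divisible} cancels the whole denominator. Thus
   $\beta\in P_{r+1}$, and $Y_Su$ is closed and lies in $P_r$.
  \item[(c)] If $S=G$ then $\tau_S=1$ and $\Psi_S(y,\lm)=y$, so $Y_Su$ is a
   linear combination of Whitney forms. Moreover, $dY_Su$ is zero for $k<m$,
   and is $\pm\phi_{*G}\int u=0$ for $k=m$. This suffices if $r\geq 1$. If
   $r=0$ then $u=0$, because a constant form is determined by its integrals
   over the $k$-dimensional faces. \qedhere
 \end{itemize}
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-extension}]
 Let $u$ be a closed bubble. Fix $i\in G$ and $S\sse G\sm\{i\}$. On the side
 $\lm_i=0$ of the cone we have $\Psi_S=\Psi_{S\cup\{i\}}$, so
 Lemma~\ref{lem-cycle}(d) shows that $Y_Su$ and $Y_{S\cup\{i\}}u$ have the
 same restriction. The terms of $Eu$ therefore cancel in pairs on that side.
 On the base $\lm_*=0$, the same lemma shows that $Y_Su$ restricts to zero
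 for $S\neq\emptyset$. There we also have $\Psi_\emptyset(y,\lm)=\lm$, so
 $Y_\emptyset u$ restricts to $u$. (These calculations are made where
 $\tau_S>0$ if $S\neq\emptyset$. That is a dense subset of the relevant face,
 and the forms are polynomial.)

 Now let $c\colon\Dl_F\to\Dl_{G^+}$ be the simplicial map that fixes $G$ and
 sends the other vertices to $*$, and put $E_G^F=c^*E$. The image of Lebesgue
 measure under $c$ is a constant multiple of $\lm_*^{|F\sm G|-1}d\lm$, so
 $c^*$ is bounded in $L^2$ and $E^F_G$ is compact. If $G\not\sse F'$ then $c$
 sends $\Dl_{F'}$ into a side of the cone. If $G\sse F'$ then $c$ restricts to
 the corresponding map for $F'$. All the claims now follow from
 Lemma~\ref{lem-Y}.
\end{proof}

\begin{corollary}\label{cor-extension}
 If $\dim F>k$, there is a compact operator
 \[ \Ext_F\colon\bigoplus_{G\subsetneq F,\;\dim G\geq k}L^2\Lm^k(\Dl_G)
      \to L^2\Lm^k(\Dl_F)
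 \]
 with the following property. Let $b=(b_G)$ be a compatible family of closed
 forms in $P_r$, with $\int b_G=0$ whenever $\dim G=k$. Then $\Ext_F(b)$ is a
 closed form in $P_r$ that restricts to $b_G$ on each proper face $G$.
\end{corollary}
\begin{proof}
 All sums in this proof run over faces of dimension at least $k$. Define
 recursively
 \[ b^\circ_G=b_G-\sum_{H\subsetneq G}E_H^Gb_H^\circ,
    \qquad
    \Ext_F(b)=\sum_{G\subsetneq F}E_G^Fb^\circ_G.
 \]
 The maps $b\mapsto b_G^\circ$ are bounded, so $\Ext_F$ is compact. We claim
 that for $b$ as in the statement, each $b_G^\circ$ is a closed bubble in
 $P_r$. This holds by assumption if $\dim G=k$. In general, induction and
 Proposition~\ref{prop-extension} show that $b^\circ_G$ is closed and lies in
 $P_r$, and that its restriction to a proper face $G'$ is
 $b_{G'}-\sum_{H\sse G'}E_H^{G'}b^\circ_H=0$. The same formula shows that
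 $\Ext_F(b)$ restricts to $b_{G'}$.
\end{proof}

\section{Potentials on a mesh}\label{sec-potentials}

Fix a $\sigma$-regular mesh and a degree function. Order the vertices, so
that each simplex is identified with a standard one. We write $\alpha_T$ for
the resulting affine map from the standard $n$-simplex $\Dl_n$ to an element
$T$. Constants in this section depend only on $n$ and $\sigma$ until the last
proof, where they also depend on $D$.

We assume that $k\geq 1$ and $k\in\{n-2,n-1\}$. The point of this is that
$k$-forms vanish on all simplices of codimension greater than two. We also
fix a form $z\in H^1\Lm^k(D)$, which must lie in $H^1_0$ if
$L\neq\emptyset$. We assume that the form $g=dz$ lies in $\Om^{k+1}(K,L)$,
with $g_T\in P_{p_T-1}$ for all elements $T$.

\begin{proposition}\label{prop-local}
 There exists $v\in V^{k,-}_p$ such that $dv=g$ and
 \[ \alpha_T^*(z-v)\in h_T^{k+1-n/2}\,|z|_{H^1(N_T)}\,\CK_0 \]
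 for every element $T$. Here $\CK_0$ is a compact subset of
 $L^2\Lm^k(\Dl_n)$ that depends only on $n$, $k$ and $\sigma$. In particular,
 $\|z-v\|_{L^2(T)}\leq Ch_T|z|_{H^1(N_T)}$.
\end{proposition}

The construction takes two lemmas. On each element $T$, let $\overline{z}_T$
be the mean of $z$, which is a constant form. Let $Q_T$ be the operator of
Proposition~\ref{prop-CM}(a), transported from $\Dl_n$ by $\alpha_T$. We put
\[ a^0_T=\overline{z}_T+Q_Tg\in P^-_{p_T},\qquad
   \xi_T=Q_T(z-\overline{z}_T)\in H^2\Lm^{k-1}(T).
\]
We then have $z=a^0_T+d\xi_T$ on $T$, and $da_T^0=g$. If $F$ is a face of $T$
of codimension $c\leq 2$, the trace theorem gives
$\xi_T|_F\in H^{2-c/2}(F)\leq H^1(F)$.

\begin{lemma}\label{lem-trace}
 Let $F$ be a simplex with $\dim F\geq k$. The form
 \[ z_F=a^0_T|_F+d(\xi_T|_F)\in L^2\Lm^k(F) \]
 does not depend on the element $T\supseteq F$. It is zero if $F\in L$.
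\end{lemma}
\begin{proof}
 If $F$ has codimension at most one then $z_F$ is the usual trace of $z$, and
 the claim is clear. This leaves the case of a simplex $G$ of codimension
 two, with $k=n-2$.

 Suppose first that $G\subset F=T\cap T'$, where $F$ has codimension one. Put
 \[ \psi=\xi_T|_F-\xi_{T'}|_F\in H^{3/2}\Lm^{k-1}(F). \]
 By the case already treated, $d\psi$ is the polynomial form
 $b=a^0_{T'}|_F-a^0_T|_F$. Let $\chi$ be a smooth function on $F$ that
 vanishes near all the facets of $F$ other than $G$. Stokes's formula gives
 \[ \int_G\chi\,b|_G=\int_Fd\chi\wedge b
     =\int_Fd\chi\wedge d\psi=\int_G\chi\,d(\psi|_G).
 \]
 The last equality holds for smooth $\psi$, and thus for all
 $\psi\in H^{3/2}$ by continuity. It follows that $b|_G=d(\psi|_G)$, so $T$
 and $T'$ give the same value for $z_G$.

 As $\overline{D}$ is a manifold, the link of $G$ is a circle or an arc. Any
 two elements containing $G$ can thus be joined by steps of the above type.
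 If $G\in L$, we choose a boundary facet $F\supset G$ and repeat the argument
 with $a^0_{T'}$ and $\xi_{T'}$ replaced by zero.
\end{proof}

\begin{lemma}\label{lem-element}
 For each element $T$ there is a form $a_T\in P^-_{p_T}$ with $da_T=g$, such
 that $\int_Ga_T=\int_Gz_G$ for all $k$-dimensional faces $G$ of $T$. If we
 rescale so that $h_T=1$, then
 \[ \|z-a_T\|_{H^1(T)}+\sum_{F\sse T,\;\dim F\geq k}
      \bigl\|z_F-a_T|_F\bigr\|_{L^2(F)}\leq C|z|_{H^1(T)}.
 \]
\end{lemma}
\begin{proof}
 Put
 \[ a_T=a^0_T+\sum_{G\subset T,\;\dim G=k}
      \Bigl(\int_Gd(\xi_T|_G)\Bigr)\phi_G.
 \]
 This has the required integrals. The coefficients of the added Whitney form
 make up a simplicial cocycle: this is Stokes's formula if $\xi_T$ is smooth,
 and it follows for $\xi_T\in H^2$ by continuity. The added form is therefore
 closed. When $h_T=1$ we have
 \[ \|\xi_T\|_{H^2(T)}\leq C\|z-\overline{z}_T\|_{H^1(T)}
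     \leq C'|z|_{H^1(T)},
 \]
 and the estimate follows from the trace theorem.
\end{proof}

\begin{remark}
 In codimension two there is no bound for $z_F$ or $a_T|_F$ alone, because
 $H^1$ has no trace there. We will only ever estimate differences.
\end{remark}

\begin{proof}[Proof of Proposition~\ref{prop-local}]
 For each simplex $F\not\in L$ with $\dim F\geq k$, choose an element
 $T(F)\supseteq F$ with $p_{T(F)}=p_F$, and put $b_F=a_{T(F)}|_F$. For
 $F\in L$ we put $b_F=0$. In both cases $b_F\in P^-_{p_F}$ and $db_F=g_F$, and
 $\int_Gb_F=\int_Gz_G$ for all $k$-dimensional faces $G$ of $F$.

 We now define compatible forms $v_F\in P^-_{p_F}$ with $dv_F=g_F$, by
 induction on the dimension. If $\dim F<k$ then $v_F=0$, and if $\dim F=k$ we
 put $v_F=b_F$. If $\dim F>k$ we put
 \[ v_F=b_F+\Ext_F\bigl((v_G-b_F|_G)_{G\subsetneq F}\bigr). \]
 The forms $v_G-b_F|_G$ are compatible and closed, and they have integral
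 zero when $\dim G=k$. They lie in $P^-_{p_F}$ because $p_G\leq p_F$. Being
 closed, they in fact lie in $P_{p_F-1}$. Corollary~\ref{cor-extension} thus
 shows that the correction term is a closed form in
 $P_{p_F-1}\leq P^-_{p_F}$, and that $v_F$ restricts to $v_G$. If $F\in L$
 then everything in the formula is zero. We have therefore defined
 $v\in V^{k,-}_p$ with $dv=g$.

 Now fix an element $T$, and rescale so that $h_T=1$. The elements in $N_T$
 are bounded in number and have diameters comparable to one. Put
 $M=|z|_{H^1(N_T)}$. For $G\sse F\sse T$ with $\dim G\geq k$,
 Lemmas~\ref{lem-trace} and~\ref{lem-element} give
 $\|z_G-b_F|_G\|_{L^2(G)}\leq CM$. We also have
 \[ v_G-b_F|_G=(v_G-z_G)+(z_G-b_F|_G). \]
 As the operators $\Ext_F$ are bounded, it follows by induction that
 $\|v_F-z_F\|_{L^2(F)}\leq CM$, and that the argument of each $\Ext_F$ has
 norm at most $CM$. On $T$ itself we have
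 \[ z-v=(z-a_T)-\Ext_T\bigl((v_G-a_T|_G)_{G\subsetneq T}\bigr). \]
 The first term has $H^1$ norm at most $CM$. The second is obtained by
 applying a fixed compact operator to a vector of norm at most $CM$. By
 Rellich's theorem we conclude that $\alpha_T^*(z-v)\in M\CK_0$ for a fixed
 compact set $\CK_0$. Undoing the rescaling gives the stated power of $h_T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-potential}]
 We may assume that $g=dw$ has norm one. By Proposition~\ref{prop-CM}(b) we
 can write $g=dz$ with $\|z\|_{H^1(D)}\leq C$, and with $z\in H^1_0$ if
 $L\neq\emptyset$. These forms $z$ lie in a fixed compact subset of $L^2$. If
 $k=0$ then $z-w$ is constant, so we can take $v=z$.

 If $k\geq 1$ we take $v$ from Proposition~\ref{prop-local}. It remains to
 show that the set of all the resulting differences $z-v$, for all
 $\sigma$-regular meshes and all degree functions, is totally bounded in
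 $L^2$. Fix $\varepsilon>0$. The sets $N_T$ have bounded overlap, so the part
 of $z-v$ on the elements with $h_T<\varepsilon$ has norm at most
 $C\varepsilon$. The number of remaining elements is bounded in terms of
 $\varepsilon$, $\sigma$ and $D$. For those elements, $\alpha_T$ lies in a
 fixed compact set of invertible affine maps, and $\alpha_T^*(z-v)$ lies in a
 fixed compact subset of $L^2\Lm^k(\Dl_n)$. The operation that transports a
 form along an invertible affine map and extends it by zero is jointly
 continuous, with values in $L^2\Lm^k(\R^n)$. The remaining part of $z-v$ is
 therefore a sum of boundedly many terms from a fixed compact set. As
 $\varepsilon$ is arbitrary, the claim follows.
\end{proof}

\section{The spectrum}\label{sec-spectrum}

The passage from discrete compactness to spectral convergence is
standard~\cite{ki:dcp,cfr:ocg,bcddh:dcp}. We include the argument because it
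is short in the present setting.

\begin{proof}[Proof of Theorem~\ref{thm-spectrum}]
 Let $\Pi$ and $\Pi_j$ be the orthogonal projections of $L^2\Lm^k(D)$ onto
 $Z$ and $Z\cap V_j$. Given $w\in X_j$, let $v$ be as in
 Theorem~\ref{thm-potential}. Then $w-v\in Z\cap V_j$, so $w=(1-\Pi_j)v$. As
 $\CK$ is bounded, this proves~(a).

 Now suppose that $(V_j)$ is approximating. Given $u\in Z$, choose
 $u_j\in V_j$ converging to $u$ in the graph norm. Then $du_j\to 0$, so
 $(1-\Pi_j)u_j\to 0$ by~(a), so $\Pi_ju_j\to u$. As $Z\cap V_j\leq Z$, it
 follows that $\Pi_j\to\Pi$ strongly. In the situation of~(b) we have
 $w_j=(1-\Pi_j)v_j$, where the forms $v_j$ lie in a fixed compact set. Along
 a subsequence they converge to some $v$, and then $w_j\to(1-\Pi)v$.

 For~(c), put $X=\CH^k\cap Z^\perp$. By Proposition~\ref{prop-CM}(b), each
 $u\in X$ has the form $(1-\Pi)z$ with $\|z\|_{H^1}\leq C\|du\|$. We can thus
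 define a compact self-adjoint operator $B$ on $L^2\Lm^k(D)$ by requiring that
 $Bf\in X$ and $\ip{dBf,du}=\ip{f,u}$ for all $u\in X$. We define $B_j$ in the
 same way using $X_j$. The positive eigenvalues of $\CH^k$ and $V_j$ are the
 reciprocals of the nonzero eigenvalues of $B$ and $B_j$, so it will suffice
 to show that $\|B_j-B\|\to 0$.

 If this fails, then after passing to a subsequence we can find unit vectors
 $f_j$ that converge weakly to some $f$, with $\|B_jf_j-Bf_j\|$ bounded away
 from zero. By~(a) and~(b) we may assume that $B_jf_j$ converges in $L^2$ to
 some $w\in X$, and that $dB_jf_j$ converges weakly to $dw$. Given $u\in X$,
 choose $u_j\in V_j$ converging to $u$ in the graph norm. Then
 $\Pi_ju_j\to\Pi u=0$, so we may replace $u_j$ by $(1-\Pi_j)u_j\in X_j$.
 Passing to the limit in the equation $\ip{dB_jf_j,du_j}=\ip{f_j,u_j}$ gives
 $w=Bf$. As $B$ is compact we also have $Bf_j\to Bf$, which is a
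 contradiction.
\end{proof}

\section{Cycles through thin faces}\label{sec-cycles}

We now fix $k$ with $1\leq k\leq n-1$, and write points of $\R^n$ as $(x,y)$
with $x\in\R^k$ and $y\in\R^{n-k}$.

\begin{construction}\label{cons-R}
 Put $U=[-1,1]^k$ and $\rho(x)=1-\max_i|x_i|$. Choose disjoint closed cubes
 $C_+,C_-\subset\R^{n-k}$, with centres $c_+$ and $c_-$. Put
 \[ R_\pm=\{(x,\rho(x)c)\st x\in U,\;c\in C_\pm\},\qquad
    U_\pm=\{(x,\rho(x)c_\pm)\st x\in U\}.
 \]
 Thus $R_+$ and $R_-$ are $n$-dimensional polyhedra that meet only along the
 sphere $\partial U\times\{0\}$, which has codimension $n-k+1$. The discs
 $U_\pm$ both have that sphere as their boundary, so $\gamma=U_+-U_-$ is a
 $k$-cycle in $R=R_+\cup R_-$.

 Choose a smooth, compactly supported function $\chi$ on $\R^{n-k}$ that is
 one near $C_+$ and zero near $C_-$. Choose a closed ball $C$ centred at the
 origin that contains both cubes and the support of $\chi$. After translating
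 and dilating $D$, we may assume that it contains the convex set
 $\{(x,\rho(x)c)\st x\in U,\;c\in C\}$. We then choose a mesh $K$ for which
 $R_\pm$ and $U_\pm$ are subcomplexes and $\rho$ is affine on each simplex.
\end{construction}

The cycle $\gamma$ bounds in $D$, so $\int_\gamma$ annihilates all closed
piecewise smooth forms. Moreover, the restrictions to $R$ of the forms in
$V_{q,r}$ lie in a finite-dimensional space that does not depend on $r$.
There is thus a constant $A_q$, independent of $r$, such that
\begin{equation}\label{eq-period}
 \Bigl|\int_\gamma w\Bigr|\leq A_q\|w\|
  \qquad\text{ for all }w\in V_{q,r}.
\end{equation}
For general forms there is no such bound, as we show next.

\begin{lemma}\label{lem-small}
 For every $\varepsilon>0$ there is a piecewise smooth $k$-form $\nu$, with
 compact support in $D$, such that $d\nu$ vanishes on $R$, and
 $|\int_\gamma\nu|\geq 1$, and $\|\nu\|<\varepsilon$. If $k\leq n-3$ we can
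 also arrange that $\|d\nu\|<\varepsilon$.
\end{lemma}
\begin{proof}
 For small $\delta>0$ put $\ell=\log(1/\delta)$. Choose a smooth function
 $f\colon\R\to[0,1]$ with $f(s)=0$ for $s\leq\delta^2$ and $f(s)=1$ for
 $s\geq\delta$, and with $|f'(s)|\leq 2/(s\ell)$ in between. Put
 $\alpha=x_1\,dx_2\wedge\dotsb\wedge dx_k$ and
 \[ \nu=\chi(y/\rho)\,d(f(\rho))\wedge\alpha. \]
 This is supported where $\delta^2\leq\rho\leq\delta$ and $y\in\rho C$. The
 form $d(f(\rho))\wedge d\alpha$ is zero, because it has degree $k+1$ and
 involves only $x$. It follows that
 \[ d\nu=d(\chi(y/\rho))\wedge d(f(\rho))\wedge\alpha, \]
 which vanishes on $R$. We also have
 \[ \int_\gamma\nu=\int_Ud(f(\rho))\wedge\alpha=-\int_Uf(\rho)\,dx, \]
 and this tends to $-2^k$ as $\delta\to 0$.

 On the support of $\nu$ we have $|\nu|=O(1/(\rho\ell))$ and
 $|d\nu|=O(1/(\rho^2\ell))$. The part of the support where
 $s\leq\rho\leq s+ds$ has volume $O(s^{n-k}ds)$, so
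 \[ \|\nu\|^2=O\Bigl(\ell^{-2}\int_{\delta^2}^\delta s^{n-k-2}\,ds\Bigr),
    \qquad
    \|d\nu\|^2=O\Bigl(\ell^{-2}\int_{\delta^2}^\delta s^{n-k-4}\,ds\Bigr).
 \]
 The first of these is $O(1/\ell)$ because $n-k\geq 1$, and the second is
 $O(1/\ell)$ if $n-k\geq 3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-failure}]
 Fix $\varepsilon>0$, and let $\nu$ be as in Lemma~\ref{lem-small}. With the
 notation of Proposition~\ref{prop-dupont} we have
 \[ \nu+d(s\nu)=I\nu-s(d\nu). \]
 The form $s(d\nu)$ restricts to zero on $R$ and on $L$. By
 Lemma~\ref{lem-approx}, we can find a piecewise polynomial form $u$ that
 restricts to zero on $R$ and $L$ and is within $\varepsilon$ of $s(d\nu)$ in
 the graph norm. Put $w=I\nu-u$. This agrees with a combination of Whitney
 forms on $R$, so it lies in $V_{q,r}$ for all large $r$. We have
 $\int_\gamma w=\int_\gamma\nu$ and
 \[ w=d(s\nu)+\nu+e,\qquad \|e\|\leq\varepsilon,\quad\|de\|\leq\varepsilon. \]
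 As $\int_\gamma$ annihilates $Z\cap V_{q,r}$, the
 inequality~\eqref{eq-period} gives
 \[ \dist_{L^2}(w,Z\cap V_{q,r})\geq 1/A_q. \]

 For~(a), note that $\pi_r(d(s\nu))\in Z\cap V_{q,r}$ and
 $w-\pi_r(d(s\nu))=\pi_r(\nu+e)$. It follows that
 $\|\pi_r\|\geq 1/(2\varepsilon A_q)$ for all large $r$.

 For~(b), we have $\|dw\|\leq 2\varepsilon$. The component of $w$ orthogonal
 to $Z\cap V_{q,r}$ thus has Rayleigh quotient at most a constant times
 $(\varepsilon A_q)^2$, and this bounds the least positive eigenvalue for all
 large $r$. As $\varepsilon$ is arbitrary, both claims follow.

 Finally, if $k\leq n-3$ we choose $r(q)$ so that $V_{q,r(q)}$ has a positive
 eigenvalue less than $1/q$. These spaces contain all the forms in
 $\Om^k(K,L)$ of degree less than $q$, so they are approximating by
 Lemma~\ref{lem-approx}. Conclusions~(a) and~(c) of
 Theorem~\ref{thm-spectrum} clearly fail. The corresponding unit eigenforms
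 $w_q$ satisfy $dw_q\to 0$, so any $L^2$ limit would be a unit vector in $Z$.
 It could not lie in $Z^\perp$, so conclusion~(b) fails as well.
\end{proof}

\appendix

\section{Recollections on polynomial forms}\label{apx-forms}

The first part of this material can be found in~\cite{afw:feec}. We write
$\Om^k_G$ for the space of real polynomial $k$-forms on $\Dl_G$, and $P_r$ for
the subspace of forms whose coefficients have degree at most $r$. Let $\kappa$
be contraction with the radial vector field centred at some point. For
$r\geq 1$ we put
\[ P_r^-=\{u\in P_r\st\kappa u\in P_r\}. \]
This does not depend on the centre. We have $P_{r-1}\leq P^-_r\leq P_r$, and
all these spaces are preserved by affine pullback. Every closed form in $P_r^-$
lies in $P_{r-1}$.

For a list $I=(i_0,\dotsc,i_q)$ of vertices, the Whitney form is
\[ \phi_I=q!\sum_{j=0}^q(-1)^j\lm_{i_j}\,
    d\lm_{i_0}\wedge\dotsb\wedge\widehat{d\lm_{i_j}}\wedge\dotsb
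     \wedge d\lm_{i_q}\in P^-_1.
\]
It is alternating in $I$, has integral one over $\Dl_I$, and restricts to zero
on any face that does not contain $I$. We have
\begin{equation}\label{eq-whitney}
 d\phi_I=\sum_{i\not\in I}\phi_{iI}.
\end{equation}
Substituting $\lm_i/\tau$ for each $\lm_i$, where $\tau$ is a nonvanishing
function, multiplies $\phi_I$ by $\tau^{-q-1}$.

\begin{proposition}[{\cite[Sections 3 and 4]{como:bog}}]\label{prop-CM}
 \begin{itemize}
  \item[(a)] On $\Dl_n$ there is an operator $Q$ that is bounded from
   $H^s\Lm^j$ to $H^{s+1}\Lm^{j-1}$ for all $s\geq 0$ and $j\geq 1$, and
   satisfies $dQ+Qd=1$ on forms of positive degree. It sends $P_{r-1}$ into
   $P_r^-$.
  \item[(b)] If $g\in d\CH^k$, then $g=dz$ for some $z\in H^1\Lm^k(D)$ with
   $\|z\|_{H^1}\leq C\|g\|$, where $C$ depends only on $D$. In the case of
   essential boundary conditions we can take $z\in H^1_0$. \qed
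 \end{itemize}
\end{proposition}

The last claim in~(a) holds because $Q$ is an average of the classical
Poincar\'e operators, each of which sends $P_{r-1}$ into $\kappa P_{r-1}$ for
the appropriate centre.

A \emph{piecewise smooth} form on $K$ is a compatible family of smooth forms
on the closed simplices. For such a $k$-form we put
$Iu=\sum_{\dim G=k}(\int_Gu)\phi_G$.

\begin{proposition}[{\cite[Chapter 2]{du:ccc}}]\label{prop-dupont}
 There is an operator $s$ of degree $-1$ on piecewise smooth forms that
 commutes with restriction to subcomplexes and satisfies $ds+sd=I-1$. \qed
\end{proposition}

\section{Approximation over simplices}\label{apx-approx}

\begin{lemma}\label{lem-approx}
 Let $u$ be a piecewise smooth $k$-form on $K$ that restricts to zero on a
 subcomplex $K'$. Then $u$ is a limit, in the $C^1$ norm on each element, of
 forms in $\Om^k(K,K')$. Moreover, $\Om^k(K,L)$ is dense in $\CH^k$.
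\end{lemma}
\begin{proof}
 For each oriented $k$-simplex $G$, let $[G]$ be the constant $k$-vector whose
 pairing with a constant form is the integral of that form over $G$. Put
 $u_G(x)=\ip{u(x),[G]}$ on the star of $G$. This function is piecewise smooth,
 and it is continuous because $[G]$ is tangent to every simplex that contains
 $G$. A constant form on a simplex is fixed by the operator $I$. Applying this
 to the value of $u$ at each point gives $u=\sum_Gu_G\phi_G$.

 Now replace each $u_G$ by its Bernstein polynomial of degree $r$ on each
 simplex of the star. The Bernstein construction commutes with restriction to
 faces, and converges in $C^1$ for smooth functions. We thus obtain piecewise
 polynomial forms that converge to $u$. Let $F$ be a simplex of $K'$. If
 $G\sse F$ then $u_G$ and its Bernstein polynomials vanish on $F$, and
 otherwise $\phi_G$ restricts to zero on $F$. The approximants therefore lie
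 in $\Om^k(K,K')$.

 The last claim follows because, on a Lipschitz domain, the smooth forms on
 $\overline{D}$ are dense in $\CH^k$ for natural boundary conditions, and the
 compactly supported smooth forms are dense for essential ones.
\end{proof}

\end{document}
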